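\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\WW}{{\mathbb W}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\sfUC}{{\mathsf{UC}}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newenvironment{proof}{\noindent{\bf Proof\,\,}}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}[thm]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

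\begin{document}
\title{The KPZ Fixed Point Solves the Inviscid Burgers Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kardar-Parisi-Zhang (KPZ) fixed point, started from any profile in its state space, is almost surely a weak solution of $\partial_t\fh=\frac14(\partial_x\fh)^2$, where the square is Wick ordered. The equation has no viscosity and no noise. At equilibrium, the error made by mollifying the nonlinearity at scale $\epsilon$ has exact order $\epsilon^{1/4}$ and is asymptotically a space-time white noise. Both results rest on a second order ergodic theorem: up to an error $t^{-1+o(1)}$ in total variation, the local law of $\fh_t$ is Wiener measure multiplied by a quadratic polynomial in the mean slope.
\end{abstract}

\section{Introduction and Main Results}

A growing one-dimensional interface is described by a random height function of space $x\in\R$ and time $t\geq 0$. The standard continuum model is the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}
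\begin{equation}\label{KPZ}
\partial_t h=\tfrac14(\partial_x h)^2+\nu\,\partial_x^2h+2\sqrt\nu\,\xi\,,
\end{equation}
driven by a space-time white noise $\xi$. Observing \eqref{KPZ} on large scales amounts to sending $\nu$ to zero. The limit \cite{QuSa,Vi} is the KPZ fixed point, a scale invariant Markov process predicted by Corwin, Quastel and Remenik \cite{CoQuRe} and constructed by Matetski, Quastel and Remenik \cite{MaQuRe}. It is expected to govern the fluctuations of generic local growth models.

Setting $\nu=0$ in \eqref{KPZ} leaves the integrated form of the inviscid Burgers equation,
\begin{equation}\label{Burgers}
\partial_t h=\tfrac14(\partial_x h)^2\,.
\end{equation}
The KPZ fixed point is not the viscosity solution of \eqref{Burgers}, which is deterministic and does not preserve Brownian motion. Whether it could be a solution of another kind is discussed in the introduction of \cite{MaQuRe}, whose authors doubt that weak solutions can be given a meaning for locally Brownian profiles. The process has since been regarded as having no differential equation for its paths (see Section 1 of \cite{QuRe}). It is known through its transition probabilities, which are Fredholm determinants \cite{MaQuRe} governed by the KP equation \cite{QuRe}, and through a variational formula in the directed landscape \cite{DaOrVi,NiQuRe}. We will show that its paths do solve \eqref{Burgers}.

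The state space $\sfUC$ consists of the upper semicontinuous $f:\R\to[-\infty,\infty)$, not identically $-\infty$, for which
$$M(f):=1\vee\sup_{x\in\R}\frac{f(x)}{1+|x|}<\infty\,.$$
Let $\sfUC_0:=\{f\in\sfUC:f(0)=0\}$, and let $\fh_t(\cdot;f)$ be the KPZ fixed point started from $f$. We write
$$\Delta f(x):=f(x)-f(0)\,,\quad \tau_zf(x):=f(z+x)-f(z)\,,\quad S_\gamma f(x):=\gamma^{-1}f(\gamma^2x)\,.$$
Throughout, $\fb$ is a two-sided Brownian motion with $\E\fb(x)^2=2|x|$, independent of the dynamics. Two symmetries from \cite{MaQuRe} will be used constantly.
\begin{itemize}
\item[(i)] Scaling: $\fh_t(\cdot;f)\stackrel{dist.}{=}S_{t^{-1/3}}\fh_1(\cdot;S_{t^{1/3}}f)$.
\item[(ii)] Equilibrium: $\Delta\fh_t(\cdot;\fb)\stackrel{dist.}{=}\fb$.
\end{itemize}

Pimentel \cite{Pi} used a coupling with the equilibrium process to prove that $\Delta\fh_t$ converges to $\fb$, as $t\to\infty$, for a large class of initial profiles. By (i), this is also a statement about small spatial scales at a fixed time. Basins of attraction were later described by Busani, Sepp\"al\"ainen and Sorensen \cite{BuSeSo}, invariant measures were classified by Dunlap and Sorensen \cite{DuSo}, and eternal solutions by Bhattacharjee, Busani and Sorensen \cite{BhBuSo}. On compact intervals, absolute continuity with respect to $\fb$ is due to Corwin and Hammond \cite{CoHa} for the narrow wedge and to Sarkar and Vir\'ag \cite{SaVi} in general. It was strengthened by Dauvergne \cite{Da} and by Tassopoulos and Sarkar \cite{TaSa1,TaSa2}.

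These results do not give a meaning to \eqref{Burgers}. The squared slope at scale $\epsilon$ has size $\epsilon^{-1}$, so one has to know the local law of the profile up to an error $o(\epsilon)$, whereas a macroscopic tilt already changes that law by $\epsilon^{1/2}$. We obtain the required expansion in Theorem \ref{Ergodic} below. Its main consequence is the following. Fix $\rho\in C_c^\infty(\R)$ with $\int\rho=1$, put $\rho_\epsilon(x):=\epsilon^{-1}\rho(x/\epsilon)$, and let $|\cdot|_q$ denote the norm of $L^q(\R)$.

\begin{thm}\label{Equation}
Let $f\in\sfUC$ and $\fh_t=\fh_t(\cdot;f)$. Almost surely,
\begin{equation}\label{Main}
\partial_t\fh_t=\frac14\,\lim_{\epsilon\to0}\Big[\big(\partial_x\fh_t*\rho_\epsilon\big)^2-\frac{2|\rho|_2^2}{\epsilon}\Big]
\end{equation}
in the sense of distributions on $(0,\infty)\times\R$.
\end{thm}

The subtracted constant is the variance of $\partial_x\fb*\rho_\epsilon$, and the limit does not depend on $\rho$. Differentiating in $x$, and using (ii) and \cite{SaVi}, we get:

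\begin{coro}
Let $u_t:=\partial_x\fh_t(\cdot;\fb)$. Then $u_t$ is a white noise for every $t$, and almost surely $\partial_tu=\frac14\lim_{\epsilon\to0}\partial_x(u*\rho_\epsilon)^2$. For $t>0$ the conditional law of $u_t$ given $u_0$ has no atoms.
\end{coro}

\begin{rem}\rm
Equation \eqref{Main} is deterministic while $\fh$ is random, so the equation has many solutions with the same initial profile. We do not prove a criterion that selects the KPZ fixed point among them. White noise solutions of an inviscid equation were constructed for the two-dimensional Euler equation in \cite{AlCr,Fl}. There the nonlinearity makes sense at a fixed time. Here it is the integration in time that makes it converge.
\end{rem}

At equilibrium we can identify the error, for a general nonlinearity. An \emph{$a$-local observable} is a Borel function $F$ of the restriction of $\Delta f$ to $[-a,a]$, for continuous $f$. Its mean at slope $\theta$ is
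$$\phi_F(\theta):=\E F\big(x\mapsto\fb(x)+\theta x\big)\,.$$
For $\fh_t=\fh_t(\cdot;\fb)$ and compactly supported $\varphi\in L^2(\R)$, set
$$R^\epsilon_t(\varphi):=\frac1\epsilon\int_0^t\!\!\int_\R F\big(S_{\sqrt\epsilon}\,\tau_x\fh_s\big)\varphi(x)\,dx\,ds-2\phi_F''(0)\int_\R\big(\fh_t(x)-\fh_0(x)\big)\varphi(x)\,dx\,.$$
The bracket in \eqref{Main} corresponds to $F_\rho(f):=(f*\rho')(0)^2-2|\rho|_2^2$, for which $\phi_{F_\rho}(\theta)=\theta^2$.

\begin{thm}\label{Noise}
Let $F$ be a local observable such that $F(\fb)$ has moments of all orders and $\phi_F(0)=\phi_F'(0)=0$.
\begin{itemize}
\item[(a)] There is $C=C(F)$ such that $\E R^\epsilon_t(\varphi)^2\leq C\epsilon^{1/2}\,t\,|\varphi|_2^2$ for all $\epsilon,t>0$ and all $\varphi$.
\item[(b)] There is $\sigma_F\geq0$ such that, as $\epsilon\to0$, the field $\epsilon^{-1/4}R_t^\epsilon(\varphi)$ converges in finite dimensional distributions to $\sigma_F\,\xi(\1_{[0,t]}\otimes\varphi)$, where $\xi$ is a space-time white noise.
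\item[(c)] For $F=F_\rho$ we have $\sigma_F>0$.
\end{itemize}
\end{thm}

\begin{rem}\rm
Part (a) is the counterpart, at the fixed point, of the second order Boltzmann-Gibbs principle of Gon\c calves and Jara \cite{GoJa}, which underlies energy solutions of \eqref{KPZ} \cite{GuPe}. Their estimate comes from the symmetric part of the generator, and degenerates as $\nu\to0$.
\end{rem}

Our substitute for the viscosity is the following form of ergodicity. Let $w_a(f):=f(a)-f(-a)$.

\begin{thm}\label{Ergodic}
For every $\alpha\in(0,1)$ there are $C,p<\infty$ with the following property. For all $f\in\sfUC_0$, $a>0$ and $t\geq a^{3/2}$ there is a polynomial $Q$ of degree at most two such that
$$\Big|\E F\big(\fh_t(\cdot;f)\big)-\E\big[F(\fb)\,Q(w_a(\fb))\big]\Big|\leq C\,M(S_{t^{1/3}}f)^p\Big(\frac{a^{3/2}}{t}\Big)^{\alpha}\sup|F|$$
for every bounded $a$-local observable $F$.
\end{thm}

For compactly supported profiles we prove this by reading the formula of \cite{MaQuRe} as the law of the maximum of a signed determinantal family of Brownian paths (Proposition \ref{Compact}). Signed determinantal measures are the basis of the solution of the exclusion process \cite{Sa,BoFePrSa}, and the path picture is modelled on the one for the Airy line ensemble \cite{CoHa,BoCoRe}. A coupling across scales, in the spirit of \cite{Pi} and of drift criteria for Markov chains \cite{MeTw}, then gives the bound for all profiles. Theorem \ref{Noise} follows because the growth speed and the squared slope have proportional means at every slope, so that a linear combination of them relaxes at the fast rate of Theorem \ref{Ergodic}. Time integrals are handled by the method of Maxwell and Woodroofe \cite{MaWo,PeUt}.

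\section{The Directed Landscape and Local Observables}

We write $\|\cdot\|_q$ for the norm of $L^q(\P)$, and $\|F\|_q:=\|F(\fb)\|_q$. A quantity is $O(a^{-\infty})$ if it is $O(a^{-k})$ for every $k$. Constants $C$ may change from line to line.

\subsection{The Basic Coupling}

Let $\cL$ be the directed landscape \cite{DaOrVi}. By \cite{NiQuRe}, all solutions can be constructed together as
\begin{equation}\label{Var}
\fh_t(y;f)=\sup_{x\in\R}\big\{f(x)+\cL(x,0;y,t)\big\}\,.
\end{equation}
We use the following known facts.
\begin{itemize}
\item[(L1)] $\cL$ is continuous, satisfies the metric composition law, and has independent increments over disjoint time intervals. Its law is invariant under shifts and 1-2-3 scaling. The process $x\mapsto\cL(x,0;0,1)+x^2$ is a stationary Airy$_2$ process. For $x\leq x'$, the difference $\cL(x',0;y,t)-\cL(x,0;y,t)$ is nondecreasing in $y$. (Sections 9 and 10 of \cite{DaOrVi}.)
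\item[(L2)] There is a random $Z\geq1$, with moments of all orders, such that
$$\big|\cL(x,0;y,t)+(x-y)^2/t\big|\leq Z\,t^{1/4}(1+|x|+|y|)^{1/2}$$
for all $x,y\in\R$ and $t\in(0,1]$. (Corollary 10.7 of \cite{DaOrVi}.)
\item[(L3)] For $m\geq1$ and $\epsilon\leq1$,
$$\P\Big(\min_{|y|\leq\epsilon}\cL(0,0;y,1)\leq1-m\Big)\leq Ce^{-m^3/C}+C\epsilon^2\,.$$
(The lower tail of the Tracy-Widom law \cite{TrWi}, and the modulus of continuity in Proposition 10.5 of \cite{DaOrVi}.)
\item[(L4)] For $f\in\sfUC$ and $t>0$, the law of $\Delta\fh_t(\cdot;f)$ on any compact interval is absolutely continuous with respect to that of $\fb$. (Theorem 1.2 of \cite{SaVi}.)
\end{itemize}
It follows from (L1) and (L2) that $\fh_t\in\sfUC$, and that $\fh_t(y)$ is finite and jointly continuous for $t>0$. If $f$ is finite and continuous then, as $t\to0$, $\fh_t(y)\to f(y)$ and the maximizers in \eqref{Var} converge to $y$, locally uniformly in $y$.

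\subsection{Localisation of Maximizers}

Let $f^{[b]}$ be equal to $f$ on $[-b,b]$ and to $-\infty$ elsewhere.

\begin{lem}\label{Local}
Let $f\in\sfUC_0$ and $r:=M(f)+Z$. For $t\in(0,1]$, every maximizer in \eqref{Var} satisfies
\begin{equation}\label{Argmax}
|x|\leq\max\{4|y|,12r\}\,.
\end{equation}
Moreover $-Z\leq\fh_1(0;f)\leq13r^2$, and for $t\in[1/2,1]$,
\begin{equation}\label{Growth}
\Delta\fh_t(y;f)\leq48r|y|+8Z\sqrt r\quad\mbox{ for all }y\,.
\end{equation}
\end{lem}

\begin{proof}
Let $x$ be a maximizer with $|x|>\max\{4|y|,1\}$. Comparing it with the point $0$ and using (L2),
$$x^2/2\leq(x^2-2xy)/t\leq M(f)(1+|x|)+2Z(1+|x|+|y|)\leq6r|x|\,.$$
This proves \eqref{Argmax}, and the bounds on $\fh_1(0;f)$ follow. If $|y|\leq3r$ then $|x|\leq12r$, and $\Delta\fh_t(y)\leq\cL(x,0;y,t)-\cL(x,0;0,t)$ gives \eqref{Growth}. If $|y|>3r$ then $|x|\leq4|y|$, so $\fh_t(y)\leq r(1+5|y|)$, while $\fh_t(0)\geq-Z$.
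\end{proof}

By \eqref{Argmax} and scaling, for all $t,b>0$ and $q\geq1$,
\begin{equation}\label{Agree}
\P\Big(\fh_s(y;\fb)\neq\fh_s(y;\fb^{[b]})\mbox{ for some }s\leq t,\ |y|\leq b/4\Big)\leq C_q\,(t^{2/3}/b)^q\,.
\end{equation}
We also need the standard fact that distant parts of $\cL$ are almost independent.

\begin{lem}\label{Mixing}
Fix $\ell>0$, and let $\cL_{z,a}$ be the restriction of $\cL$ to pairs of points in $[z-a,z+a]\times[0,\ell]$. For $|z|\geq7a$, the law of $(\cL_{0,a},\cL_{z,a})$ is within total variation distance $O(a^{-\infty})$ of the product of its marginals.
\end{lem}

\begin{proof}
Rescaled exponential last-passage percolation converges in law to $\cL$, jointly with its geodesics between fixed endpoints \cite{DaVi}. The geodesic of $\cL$ from $(x,-1)$ to $(x,\ell+1)$ stays within distance $a/2$ of $x$, outside an event of probability $O(a^{-\infty})$ (Proposition 12.3 of \cite{DaOrVi}). Take $x\in\{\pm2a,z\pm2a\}$, and suppose that each of the four lattice geodesics stays within distance $a$ of its $x$. By planarity, the two families of passage times are then unchanged if paths are confined to the strips of half-width $3a$ around $0$ and $z$. The confined families are independent. The bound passes to the limit because total variation distance is lower semicontinuous under weak convergence.
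\end{proof}

\subsection{Balanced Observables}

For an $a$-local $F$ with $\|F\|_2<\infty$, the Cameron-Martin formula gives
\begin{equation}\label{CM}
\phi_F(\theta)=\E\big[F(\fb)\exp\big(\theta w_a(\fb)/2-\theta^2a/2\big)\big]\,.
\end{equation}
Call $F$ \emph{balanced} if $\phi_F(0)=\phi_F'(0)=\phi_F''(0)=0$. By \eqref{CM}, this means that $\E[F(\fb)w_a(\fb)^j]=0$ for $j=0,1,2$. Let $\bar w_a:=w_a/\sqrt a$, so that the law of $\bar w_a(\fb)$ does not depend on $a$. Fix bounded functions $\pi_0,\pi_1,\pi_2$ on $\R$ with $\E[\pi_i(\bar w_a(\fb))\,\bar w_a(\fb)^j]=\1\{i=j\}$ for $j=0,1,2$. Then
\begin{equation}\label{Proj}
F^\circ:=F-\sum_{j=0}^2\E\big[F(\fb)\,\bar w_a(\fb)^j\big]\,\pi_j(\bar w_a)
\end{equation}
is $a$-local and balanced.

The next proposition is the only place where we use the formula for the transition probabilities. It is proved in Section \ref{ProofProp}.

\begin{prop}\label{Compact}
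Let $\alpha\in(0,1)$ and $b,M_0\geq1$. There is $C$ such that
$$\big|\E F\big(S_{\sqrt\epsilon}\,\fh_1(\cdot;f^{[b]})\big)\big|\leq C\epsilon^{3\alpha/2}$$
for all $\epsilon\in(0,1]$, all $f\in\sfUC_0$ with $M(f)\leq M_0$, and all balanced $1$-local $F$ with $|F|\leq1$.
\end{prop}

\section{Proof of Theorem \ref{Ergodic}}

By scaling we may take $a=1$. It is enough to prove the bound, with $Q=0$, for balanced $F$ with $|F|\leq1$. Indeed, applying this to $F^\circ$ gives the theorem with $Q(w)=\sum_jw^j\,\E\pi_j(w_1(\fh_t(\cdot;f)))$.

For $g\in\sfUC_0$, $t>0$ and $T\geq1$ define
$$v_t(g):=\E F\big(S_{t^{-1/3}}\fh_1(\cdot;g)\big)\,,\qquad A_T:=\sup_{t\leq T}\,\sup_{g\in\sfUC_0}\frac{t^\alpha|v_t(g)|}{M(g)^p}\leq T^\alpha\,.$$
By (i), we have to bound $A_T$ uniformly in $T$ and $F$. We will show that $A_T\leq C+A_T/2$. Times $t\leq1$ contribute at most $1$, so let $1\leq t\leq T$.

Set $\lambda:=100$, and choose $p$ with $(2/3)^p\lambda^3\leq1/2$. Define a Markov chain on $\sfUC_0$ by
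$$g_0:=g\,,\qquad g_j:=S_{1/\lambda}\Delta\fh_{1-\lambda^{-3}}(\cdot;g_{j-1})\,,$$
where step $j$ uses a fresh copy of $\cL$, with constant $Z_j$ in (L2). Put $t_j:=t\lambda^{-3j}$. The Markov property and scaling give $v_t(g)=\E v_{t_1}(g_1)$, so $v_{t_j}(g_j)$ is a martingale. By \eqref{Growth}, with $r=M(g_{j-1})+Z_j$,
\begin{equation}\label{Drift}
M(g_j)\leq\max\big\{48r/\lambda\,,\,8\lambda Z_j\sqrt r\big\}\leq\tfrac12M(g_{j-1})+CZ_j^2\,.
\end{equation}

\paragraph{Steep profiles.} By \eqref{Drift}, there is $M_0$ such that $\|M(g_1)\|_p\leq\frac23M(g)$ whenever $M(g)\geq M_0$. For such $g$,
$$t^\alpha|v_t(g)|\leq\lambda^3A_T\,\E M(g_1)^p\leq\tfrac12A_TM(g)^p\,.$$

\paragraph{Moderate profiles.} Suppose that $M(g)\leq M_0$. Let $b\geq4$, and run a second chain $\tilde g_j$ from $g^{[b]}$ with the same landscapes. By \eqref{Drift}, each moment of $M_j^*:=M(g_j)+M(\tilde g_j)$ is bounded uniformly in $j$, $b$ and $g$. Let $J\geq1$ be the first $j$ such that $g_j$ and $\tilde g_j$ differ somewhere on $[-2^jb,2^jb]$.

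If $J>j$ and $12(M^*_j+Z_{j+1})\leq2^jb$, then \eqref{Argmax} shows that $g_{j+1}(x)=\tilde g_{j+1}(x)$ for $|x|\leq\lambda^22^jb/4$, so $J>j+1$. The Markov and Cauchy-Schwarz inequalities therefore give, for every $q$,
$$\E\big[(M^*_j)^p\,;\,J=j\big]\leq C_q(2^jb)^{-q}\,.$$
Let $N$ be such that $t_N\in[1,\lambda^3)$. The observable in $v_{t_N}$ depends only on the solution in $[-1,1]$. Hence, by \eqref{Argmax} again,
$$\E\big[|v_{t_N}(g_N)-v_{t_N}(\tilde g_N)|\,;\,J>N\big]\leq2\,\P\big(12(M^*_N+Z_{N+1})>2^Nb\big)\leq C_q2^{-Nq}\,.$$
Fix $q$ with $2^q\geq2\lambda^3$, and stop both martingales at $J\wedge N$. We get
$$t^\alpha\big|v_t(g)-v_t(g^{[b]})\big|\leq A_T\sum_{j=1}^N\lambda^{3j}C_q(2^jb)^{-q}+C_q\,t\,2^{-Nq}\leq C_qb^{-q}A_T+C\,.$$
Now fix $b$ so large that $C_qb^{-q}\leq1/2$. Proposition \ref{Compact} with $\epsilon=t^{-2/3}$ gives $t^\alpha|v_t(g^{[b]})|\leq C$. Thus $t^\alpha|v_t(g)|\leq C+A_T/2$, and the proof is complete. \hfill$\Box$

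\section{Proof of Theorem \ref{Noise}}

In this section $\fh_t=\fh_t(\cdot;\fb)$, with natural filtration $(\cF_t)$. The observable $F$ is as in Theorem \ref{Noise}, and $c:=2\phi_F''(0)$. The semigroup $P_tG(f):=\E G(\Delta\fh_t(\cdot;f))$ is a contraction for $\|\cdot\|_2$. For centered $G$ with $\|G\|_2<\infty$, put
$$G[\varphi](f):=\int G(\tau_xf)\varphi(x)\,dx\,,\qquad\tn G:=\sup_{\varphi}\frac{\|G[\varphi]\|_2}{|\varphi|_2}\,,$$
where $\varphi$ ranges over compactly supported functions. Since $\fb$ has independent increments,
\begin{equation}\label{Schur}
\tn G\leq2\sqrt a\,\|G\|_2\quad\mbox{ if $G$ is centered and $a$-local.}
\end{equation}

\subsection{The Growth Speed as an Observable}

For $f\in\sfUC_0$ let $V(f):=\E\fh_1(0;f)$, and set $G:=F-cV$.

\begin{lem}\label{Approx}
For every $a\geq1$ there is a balanced $a$-local observable $G^a$ with $|G^a|\leq Ca$ and $\|G-G^a\|_2=O(a^{-\infty})$.
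\end{lem}

\begin{proof}
Stationarity gives $\E\fh_2(0)=2\,\E\fh_1(0)$, and scaling gives $\E\fh_2(0)=2^{1/3}\E\fh_1(0)$. Hence $\E\fh_1(0)=0$. Since $\theta x-x^2=\theta^2/4-(x-\theta/2)^2$, the stationarity of the Airy$_2$ process and of the increments of $\fb$ then gives $\phi_V(\theta)=\theta^2/4$.

Let $V^a(f):=V(f^{[a]})$, which is $a$-local. By Lemma \ref{Local}, the moments of $V^a(\fb)$ are bounded uniformly in $a$, and
$$\|V-V^a\|_2=O(a^{-\infty})\,,\qquad\sup_{|\theta|\leq1}\big|\phi_{V^a}(\theta)-\theta^2/4\big|=O(a^{-\infty})\,.$$
By \eqref{CM}, $|\phi_{V^a}'''(\theta)|\leq Ca^{3/2}$ for $|\theta|\leq a^{-1/2}$. Taking finite differences with step $a^{-k}$, for arbitrary $k\geq1$, we obtain $\phi'_{V^a}(0)=O(a^{-\infty})$ and $\phi''_{V^a}(0)=\frac12+O(a^{-\infty})$.

Suppose that $a$ is so large that $F$ is $a$-local. By the choice of $c$ and \eqref{CM}, the three coefficients in \eqref{Proj} for $F-cV^a$ are $O(a^{-\infty})$. Truncating $F-cV^a$ at level $a$ changes it by $O(a^{-\infty})$ in $L^2$. Let $G^a$ be the result of applying \eqref{Proj} to the truncation. For smaller $a$ take $G^a=0$.
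\end{proof}

\begin{lem}\label{Decay}
For all $t\geq0$ we have $\tn{P_tG}\leq C(1+t)^{-3/5}$.
\end{lem}

\begin{proof}
Let $\eta:=1/100$ and $\alpha:=1-\eta$. The variable $M(S_{t^{1/3}}\fb)$ has the law of $M(\fb)$, which has all moments. For $t\geq1$, Theorem \ref{Ergodic} with $a=t^\eta$ gives
$$\|P_tG\|_2\leq\|G-G^a\|_2+Ca\,(a^{3/2}/t)^\alpha\leq Ct^{-1+4\eta}\,.$$
For $b\geq b_0:=4(1+t)^{2/3+\eta}$, define the $b$-local observable
$$U^b(f):=\E G^{b/4}\big(\fh_t(\cdot;f^{[b]})\big)\,.$$
By Lemma \ref{Approx} and \eqref{Agree}, $\|P_tG-U^b\|_2=O(b^{-\infty})$, uniformly in $t$. Write
$$P_tG=U^{b_0}+\sum_{j\geq0}\big(U^{2^{j+1}b_0}-U^{2^jb_0}\big)\,.$$
Since $P_tG$ is centered, we may center each term and apply \eqref{Schur}. This gives
$$\tn{P_tG}\leq2\sqrt{b_0}\,\|P_tG\|_2+O(b_0^{-\infty})\leq C(1+t)^{-2/3+5\eta}\,,$$
and $2/3-5\eta>3/5$.
\end{proof}

\subsection{The Variance Bound}

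Define
$$m_t(x):=\int_0^tF(\tau_x\fh_s)\,ds-c\big(\fh_t(x)-\fh_0(x)\big)\,,\qquad\cM_t(\varphi):=\int m_t(x)\varphi(x)\,dx\,.$$
With $N:=\epsilon^{-3/2}$ and $\varphi^\epsilon(x):=\epsilon^{1/2}\varphi(\epsilon x)$, scaling gives, jointly in $t$ and $\varphi$,
\begin{equation}\label{Scale}
\epsilon^{-1/4}R^\epsilon_t(\varphi)\stackrel{dist.}{=}N^{-1/2}\cM_{Nt}(\varphi^\epsilon)\,.
\end{equation}
As $|\varphi^\epsilon|_2=|\varphi|_2$, part (a) is the bound $\|\cM_t(\varphi)\|_2\leq C\sqrt t\,|\varphi|_2$.

\begin{lem}\label{Covariance}
Fix $\ell>0$, and let $m$ be either $m_\ell$ or $\fh_\ell-\fh_0$. Then $m$ is a centered stationary process with moments of all orders, and
$$\big|\Cov(m(0),m(z))\big|+\E\big|\Cov(m(0),m(z)\mid\fb)\big|=O(|z|^{-\infty})\,.$$
\end{lem}

\begin{proof}
Only the decay needs an argument. In the definition of $m(0)$, replace the initial profile by $\fb^{[a]}$, and truncate $F$ and the height at level $a$. Call the result $m^a(0)$, and let $m^a(z)$ be its translate. Then $|m^a|\leq Ca$, and $\|m(0)-m^a(0)\|_2=O(a^{-\infty})$ by \eqref{Agree}. For large $a$, the variable $m^a(z)$ is a function of $\cL_{z,a}$ and of the increments of $\fb$ on $[z-a,z+a]$. Take $a=|z|/7$. The conditional covariance of $m^a(0)$ and $m^a(z)$ given $\fb$ is $O(a^{-\infty})$ by Lemma \ref{Mixing}, and their conditional means are independent.
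\end{proof}

Write $H_t:=\int\fh_t\varphi$. Lemma \ref{Covariance} and scaling give $\|H_t-H_0\|_2\leq Ct^{2/3}|\varphi|_2$. Together with \eqref{Schur}, this proves the required bound for $t\leq1$.

Next, $V[\varphi](\fh_s)=\E[H_{s+1}-H_s\mid\cF_s]$, and
$$\int_0^t(H_{s+1}-H_s)\,ds=H_t-H_0+\int_0^1(H_{t+s}-H_t)\,ds-\int_0^1(H_s-H_0)\,ds\,.$$
So $\E[\cM_t(\varphi)\mid\cF_0]$ differs from $\int_0^t(P_sG)[\varphi](\fb)\,ds$ by at most $C|\varphi|_2$ in $L^2$. By Lemma \ref{Decay},
\begin{equation}\label{Cond}
\big\|\E[\cM_t(\varphi)\mid\cF_0]\big\|_2\leq Ct^{2/5}|\varphi|_2\quad\mbox{ for }t\geq1\,.
\end{equation}
Part (a) now follows from the next lemma, a special case of the inequality in \cite{PeUt}, applied to $A_n=\cM_n(\varphi)$.

\begin{lem}\label{Dyadic}
Let $A_n$ be the partial sums of a stationary sequence adapted to a stationary filtration $(\mathcal G_n)$. If $\|A_1\|_2\leq K$ and $\|\E[A_n\mid\mathcal G_0]\|_2\leq Kn^{2/5}$ for all $n$, then $\|A_n\|_2\leq CK\sqrt n$, with $C$ absolute.
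\end{lem}

\begin{proof}
Expanding the square gives $\|A_{2n}\|_2^2\leq2\|A_n\|_2^2+2Kn^{2/5}\|A_n\|_2$. Hence
$$\frac{\|A_{2n}\|_2}{\sqrt{2n}}\leq\frac{\|A_n\|_2}{\sqrt n}+Kn^{-1/10}\,.$$
This proves the claim for powers of two. For general $n$, use its binary expansion and the triangle inequality.
\end{proof}

\subsection{The White Noise Limit}

Fix an integer $\ell\geq1$. Write the increment $\cM_{(k+1)\ell}(\varphi^\epsilon)-\cM_{k\ell}(\varphi^\epsilon)$ as $d_k+e_k$, where $e_k$ is its conditional expectation given $\cF_{k\ell}$. By \eqref{Cond}, Lemma \ref{Dyadic} applies to $\sum_{k<n}e_k$ with $K=C\ell^{2/5}|\varphi|_2$. Hence
\begin{equation}\label{MartApprox}
\limsup_{\epsilon\to0}N^{-1/2}\Big\|\cM_{Nt}(\varphi^\epsilon)-\sum_{k<Nt/\ell}d_k\Big\|_2\leq C\ell^{-1/10}\sqrt t\,|\varphi|_2\,.
\end{equation}

We check the hypotheses of the martingale central limit theorem (Corollary 3.1 of \cite{HaHe}) for the array $N^{-1/2}d_k$. First, $\|d_k\|_8\leq C_\ell|\varphi^\epsilon|_1=C_\ell\,\epsilon^{-1/2}|\varphi|_1$, so
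$$\sum_{k<Nt/\ell}\E|N^{-1/2}d_k|^8=O(N^{-3}\epsilon^{-4})=O(\epsilon^{1/2})\,.$$
Second, with $\kappa_\ell(\fb,z):=\Cov(m_\ell(0),m_\ell(z)\mid\fb)$,
$$\E[d_0^2\mid\cF_0]=\int dz\int\epsilon\,\varphi(\epsilon x)\,\varphi(\epsilon x+\epsilon z)\,\kappa_\ell(\tau_x\fb,z)\,dx\,.$$
For fixed $z$, the inner integral converges in $L^1$ to $|\varphi|_2^2\,\E\kappa_\ell(\fb,z)$, by the ergodic theorem. Lemma \ref{Covariance} provides domination in $z$. So $\E[d_0^2\mid\cF_0]\to\ell\sigma_\ell^2|\varphi|_2^2$ in $L^1$, where $\sigma_\ell^2:=\ell^{-1}\int\E\kappa_\ell(\fb,z)\,dz$. By stationarity, the sum of the conditional variances of the array converges in $L^1$ to $\sigma_\ell^2t|\varphi|_2^2$.

Thus $N^{-1/2}\sum_{k<Nt/\ell}d_k$ converges to a centered Gaussian with that variance, and its second moment converges too. By \eqref{MartApprox}, $(\sigma_\ell)$ is a Cauchy sequence. Call its limit $\sigma_F$. Letting $\ell\to\infty$ and using \eqref{Scale}, we get (b) for a single pair $(t,\varphi)$, with convergence of the second moment. A linear combination of finitely many pairs corresponds to a test function that is piecewise constant in time, and the same estimates hold on each piece. This proves (b).

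\subsection{Nondegeneracy}

Take $F=F_\rho$ and $\varphi=\1_{[0,L]}$. Given $\fh_0,\fh_2,\dots,\fh_{2n}$, the pieces of the path between these times are independent, so
$$\E\cM_{2n}(\varphi)^2\geq n\,\E\Var\big(\cM_2(\varphi)\mid\fh_0,\fh_2\big)\,.$$
By \eqref{Scale} and the convergence of second moments, it is enough to bound the last expectation from below by a positive multiple of $L$, for large $L$. We do this by moving the profile at time $1$ in a way that is invisible at times $0$ and $2$.

The process $(\fh_t(0)-\fh_{t-s})_{s\leq t}$ has the law of $(\fh_s)_{s\leq t}$. For $s\in\{0,t\}$ this is the scaling limit \cite{MaQuRe} of the same identity for the totally asymmetric exclusion process in its Bernoulli$(1/2)$ equilibrium, and the Markov property extends it to paths. Therefore $(\fh_{1+s}-\fh_1(0))_{|s|\leq1}$ has the law of $(h_s)_{|s|\leq1}$, where
$$h_0:=\fb\,,\qquad h_{\pm s}(y):=\pm\sup_x\big\{\pm\fb(x)+\cL^\pm(x,0;y,s)\big\}\quad(s>0)\,,$$
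and $\fb$ and the two landscapes $\cL^\pm$ are independent. Let $X_s(y)$ be the rightmost optimizer for $h_s(y)$. It is nondecreasing in $y$ by (L1). We have to show that
\begin{equation}\label{Lower}
\liminf_{L\to\infty}\frac1L\,\E\Var(Y_L\mid h_{-1},h_1)>0\,,\quad\mbox{ where }Y_L:=\int_{-1}^1\!\int_0^L(h_s*\rho')(x)^2\,dx\,ds\,.
\end{equation}

Let $\delta\in(0,1)$, and let $e\geq0$ be the tent function on $[0,\delta]$ with $\int(e')^2=2$. For an integer $D\geq4$, decompose
$$\fb=\hat\fb+\sum_{k\in D\ZZ}\zeta_k\,e(\cdot-k)\,,\qquad\zeta_k:=\frac12\int e'(x-k)\,d\fb(x)\,.$$
The $\zeta_k$ are independent standard Gaussians, independent of $\mathcal E:=\sigma(\hat\fb,\cL^+,\cL^-)$. The height $h_s(y)$ is Lipschitz in $\zeta_k$, with derivative $e(X_s(y)-k)$ almost everywhere. Hence
$$\partial_{\zeta_k}Y_L=2\int_{-1}^1\!\int_0^L(h_s*\rho')(x)\,\big(e(X_s(\cdot)-k)*\rho'\big)(x)\,dx\,ds\,.$$
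By \eqref{Argmax} and stationarity, the integrand is $O(|x-k|^{-\infty})$ in $L^1(\P)$. Let $\Gamma_k$ be the same integral with $x$ ranging over $\R$. Then
\begin{equation}\label{Bulk}
\sum_{k\in D\ZZ\cap[0,L]}\E\big|\partial_{\zeta_k}Y_L-\Gamma_k\big|\leq C\,,\qquad\Gamma_0=\int_{-1}^1\!\int_\R\psi_s(y)\,e(X_s(y))\,dy\,ds\,,
\end{equation}
where $\psi_s(y):=2\int(h_s*\rho')(x)\rho'(x-y)\,dx$ is continuous in $(s,y)$.

Say that $k$ is \emph{hidden at time $s$} if, for both signs, the maximum of $\pm\fb+\cL^\pm(\cdot,0;k,s)$ over $[k,k+\delta]$ is strictly smaller than each of its maxima over $[k-1,k]$ and $[k+\delta,k+1]$. By the monotonicity in (L1), no point of $[k,k+\delta]$ is then an optimizer for $h_{\pm s}(y)$, for any $y$. By metric composition this remains true for all larger $s$. With the other variables fixed, the values of $\zeta_k$ for which $k$ is hidden at time $1$ form an open, $\mathcal E$-measurable interval $I_k$, possibly empty. The pair $(h_{-1},h_1)$ does not change while $\zeta_k$ moves in $I_k$.

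We claim that almost surely, for all small $\delta$, both $\zeta_0\in I_0$ and $\Gamma_0\neq0$. By (L4), each process $\pm\fb+\cL^\pm(\cdot,0;0,s)$ exceeds its value at $0$ on both sides of the origin, arbitrarily close to it. So, for every rational $s>0$, the origin is hidden at time $s$ once $\delta$ is small. Recall also that $X_s(y)$ is monotone in $y$ and tends to $y$ as $s\to0$. It follows that the set $\{(s,y):e(X_s(y))>0\}$ has positive area, and shrinks to the point $(0,0)$ as $\delta\to0$. Since $\psi_0(0)$ is a nondegenerate Gaussian, $\psi$ eventually has a constant nonzero sign on this set. This proves the claim.

Fix $\delta$ such that $\P(\zeta_0\in I_0,\,\Gamma_0\neq0)>0$. This event does not depend on $D$. Along $D=2^j$, the $\sigma$-fields $\sigma(\mathcal E,\zeta_0)$ increase to the full one. So we can fix $D$ such that $\E[\Gamma_0\mid\mathcal E,\zeta_0]$ does not vanish almost surely on $\{\zeta_0\in I_0\}$. As $I_0$ is open, there are $\chi\in C_c^\infty(\R)$ and $B_0\in\mathcal E$, with $\operatorname{supp}\chi\subset I_0$ on $B_0$, such that
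$$\gamma:=\E[\Gamma_0\1_{B_0}\chi(\zeta_0)]\neq0\,.$$
Let $B_k$ be the translates of $B_0$, and put
$$T_L:=\sum_{k\in D\ZZ\cap[0,L]}\1_{B_k}\big(\zeta_k\chi(\zeta_k)-\chi'(\zeta_k)\big)\,.$$
The summands are bounded and orthogonal, so $\E T_L^2\leq CL$. Integrating each summand over its own $\zeta_k$ shows that $\E[T_L\mid h_{-1},h_1]=0$. Gaussian integration by parts and \eqref{Bulk} give $\E[T_LY_L]=\gamma L/D+O(1)$. By the Cauchy-Schwarz inequality,
$$\E\Var(Y_L\mid h_{-1},h_1)\geq\frac{\E[T_LY_L]^2}{\E T_L^2}\,,$$
which proves \eqref{Lower} and part (c). \hfill$\Box$

\section{Proof of Theorem \ref{Equation}}

We start with the initial profile $\fb$. Let $\mathcal Q^\epsilon_t(x)$ be the bracket in \eqref{Main}. For $F=F_\rho$, the variable $R_t^\epsilon(\varphi)$ is the integral of $\varphi$ against the continuous function
$$R^\epsilon_t(x)=\int_0^t\mathcal Q^\epsilon_s(x)\,ds-4\big(\fh_t(x)-\fh_0(x)\big)\,.$$
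Fix $n\geq1$, and let $\mathcal H:=L^2\big([0,1];H^{-1}(-n,n)\big)$. The Dirichlet eigenvalues of $(-n,n)$ have summable reciprocals. Applying Theorem \ref{Noise}(a) to the eigenfunctions, we get $\E\|R^\epsilon\|^2_{\mathcal H}\leq C\epsilon^{1/2}$.

To obtain almost sure convergence we differentiate in $\epsilon$. We have $\epsilon\,\partial_\epsilon\mathcal Q^\epsilon_s(x)=\epsilon^{-1}\dot F(S_{\sqrt\epsilon}\,\tau_x\fh_s)$, where
$$\dot F:=\frac{d}{du}F_{\rho_u}\Big|_{u=1}$$
is a local quadratic observable. Since $\phi_{F_{\rho_u}}(\theta)=\theta^2$ for every $u$, we have $\phi_{\dot F}=0$. Theorem \ref{Noise}(a) for $\dot F$ gives $\E\|\partial_\epsilon R^\epsilon\|_{\mathcal H}\leq C\epsilon^{-3/4}$, which is integrable at zero. Hence $R^\epsilon$ converges in $\mathcal H$ almost surely, and the limit must be zero. Differentiating in $t$, and letting $n$ range over the integers, we obtain \eqref{Main} on $(0,1)\times\R$.

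Now let $f\in\sfUC$ and $s>0$. Put $g:=\Delta\fh_s(\cdot;f)$, which is independent of the landscape after time $s$. Let $g^b$ be equal to $g$ on $[-b,b]$, and set $g^b(\pm(b+x)):=g(\pm b)+\fb(\pm x)$ for $x\geq0$, with an independent $\fb$. By (L4), the law of $g^b$ on the whole line is absolutely continuous with respect to that of $\fb$. So the solution started from $g^b$ at time $s$ satisfies \eqref{Main} on $(s,s+1)\times\R$ almost surely.

We have $M(g^b)\leq M(g)+M(\fb)$ for every $b$. By \eqref{Argmax}, the solutions started from $g$ and from $g^b$ at time $s$ agree on $(s,s+1]\times[-b/4,b/4]$ with probability tending to one as $b\to\infty$. Therefore $\fh(\cdot;f)$ satisfies \eqref{Main} on $(s,s+1)\times(-n,n)$ almost surely. Countably many such sets cover $(0,\infty)\times\R$, and a partition of unity finishes the proof. \hfill$\Box$

\section{Proof of Proposition \ref{Compact}}\label{ProofProp}

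In this section constants depend only on $\alpha$, $b$ and $M_0$. Let $h$ be the restriction of $\fh_1(\cdot;f^{[b]})$ to $[-\epsilon,\epsilon]$. Let $\WW$ be the $\sigma$-finite measure on $C[-\epsilon,\epsilon]$ under which the starting point has Lebesgue measure and the increments are those of $\fb$. For a path $\omega$ write
$$u:=\omega(-\epsilon)\,,\qquad v:=\omega(\epsilon)\,,\qquad r:=\max\omega-\min\omega\,,$$
and similarly $u_j,v_j,r_j$ for $\omega_j$. Under the law of the increments, $\E[r^3e^{Kr}]\leq C_K\epsilon^{3/2}$ for every $K$.

\paragraph{The formula.} Let $H(z,z')\,dz'$ be the probability that a Brownian motion with diffusion coefficient $2$, started from $z$ at time $-b$, meets the hypograph of $f$ during $[-b,b]$ and ends in $dz'$ at time $b$. Set $\kappa:=b+2$, and for $|x|\leq b+1$,
$$A_x(w):=e^{2x^3/3+xw}\operatorname{Ai}(w+x^2)=\frac1{2\pi i}\int_{\kappa+i\R}e^{\zeta^3/3+x\zeta^2-w\zeta}\,d\zeta\,.$$
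Define
$$K(v,u):=\iint A_{-b-\epsilon}(v-z)\,H(z,z')\,A_{-b-\epsilon}(u-z')\,dz\,dz'\,.$$
Let $-\epsilon=x_1<\dots<x_k=\epsilon$, let $y_1,\dots,y_k\in\R$, and let $E:=\{\omega:\omega(x_i)>y_i\mbox{ for some }i\}$. The path integral formula for the KPZ fixed point states that
$$\P(h\notin E)=\det(I-\Pi_EK)_{L^2(\R)}\,,$$
where $\Pi_E(u,v)$ is the density of $(u,v)$ under $\WW$ restricted to $E$. This is Proposition 4.3 of \cite{MaQuRe}. For the form of the kernel when the profile has compact support, see Section 4.1 of \cite{MaQuRe} or Section 1.1 of \cite{QuRe}. Expanding the determinant in its Fredholm series, and using linearity in each row, we get
\begin{equation}\label{Series}
\P(h\notin E)=\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{E^n}\cD_n\,d\WW^{\otimes n}\,,\qquad\cD_n(\mathbf u,\mathbf v):=\det\big[K(v_i,u_j)\big]_{i,j=1}^n\,.
\end{equation}

Since $\kappa+x\geq1$, the contour integral gives $|A_x(w)|\leq C\exp(-\kappa\Re w+(\Im w)^2/4)$. Since $f\leq M_0(1+b)$ on $[-b,b]$,
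$$\iint e^{\kappa(z+z')}H(z,z')\,dz\,dz'\leq\frac1{2\kappa}\,\E\exp\Big(\kappa\fb(2b)+2\kappa M_0(1+b)-2\kappa\min_{[0,2b]}\fb\Big)\leq C\,.$$
So $K$ is entire in both variables, and
\begin{equation}\label{Kernel}
|K(v,u)|\leq C\exp\Big(-\kappa\Re(u+v)+\tfrac14(\Im u)^2+\tfrac14(\Im v)^2\Big)\,.
\end{equation}
This is the only property of $K$ that we need.

\paragraph{A bound on the determinants.} For $m\geq1$ let $\Omega:=\{\omega:\max\omega>-m\}$. The point of the next lemma is that the exponent $5/2$ is smaller than the exponent $3$ in (L3).

\begin{lem}\label{Det}
For every $m\geq1$ there is a function $\Theta\geq0$ on paths such that $\int_\Omega\Theta\,d\WW\leq1/4$ and
\begin{equation}\label{Weight}
\sup_u\Theta\1_\Omega+\int\Theta\1_\Omega\,du\leq Ce^{Cr}\quad\mbox{ for fixed increments,}
\end{equation}
with the following property. Let $\omega_1,\dots,\omega_n$ be paths, and let $u_j',v_j'$ be complex numbers with $|u'_j-u_j|\leq1$ and with $v'_j$ within distance $1$ of the range of $\omega_j$. Then
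$$|\cD_n(\mathbf u',\mathbf v')|\leq\Lambda_n:=n!\,e^{Cm^{5/2}}\prod_{j=1}^n\Theta(\omega_j)\,.$$
\end{lem}

\begin{proof}
Cut $\R$ into cells $[i\sqrt m,(i+1)\sqrt m)$. Let $n_i$ be the number of the $u_j$ in cell $i$, and let $a_j$ be the left endpoint of the cell of $u_j$. The determinant $\cD_n$ is entire and antisymmetric in $\mathbf u$, so it is divisible by $\prod_{j<l}(u_j-u_l)$. Hence the entire function
$$z\mapsto\cD_n\big(\mathbf a+z(\mathbf u'-\mathbf a),\mathbf v'\big)$$
vanishes at $z=0$ to order at least $\sum_i\binom{n_i}2$. On the circle $|z|=\exp(1)$ we have $|z(u'_j-a_j)|\leq6\sqrt m$. We bound the $n!$ terms of the determinant on this circle by \eqref{Kernel}, and apply the Schwarz lemma at $z=1$:
$$|\cD_n(\mathbf u',\mathbf v')|\leq n!\,\exp\Big(-\sum_i\binom{n_i}2\Big)\prod_{j=1}^n\exp\big(C_0m-2\kappa u_j+\kappa r_j\big)\,.$$
Let $\beta\geq1$. At most $2\beta\sqrt m+2$ cells meet $[-\beta m,\beta m]$, and for these we use $\binom{n_i}2\geq\beta mn_i-(\beta m+1)^2$. In the other cells $|u_j|\geq\beta m$. Therefore
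$$\sum_i\binom{n_i}2+\sum_j|u_j|\geq\beta mn-C_\beta m^{5/2}\,.$$
The bound on $\cD_n$ thus holds with
$$\Theta(\omega):=\exp\big((C_0-\beta)m+|u|-2\kappa u+\kappa r\big)\,.$$
On $\Omega$ we have $u>-m-r$, so the left side of \eqref{Weight} is at most $C\exp((C_0+2\kappa+1-\beta)m+Cr)$. It remains to take $\beta$ to be a large constant.
\end{proof}

\paragraph{The law of the path.} For $S\subset\{1,\dots,n\}$, let $\omega_S$ be the pointwise maximum of the constant $-m$ and the paths $\omega_j$, $j\in S$. For a bounded Borel function $\Phi$ on $C[-\epsilon,\epsilon]$, put
$$\nabla^n\Phi(\omega_1,\dots,\omega_n):=\sum_S(-1)^{n-|S|}\,\Phi(\omega_S)\,.$$
This vanishes outside $\Omega^n$, and is bounded by $2^n\sup|\Phi|$. We claim that
\begin{equation}\label{Law}
\E\Phi\big(h\vee(-m)\big)=\sum_{n\geq0}\frac1{n!}\int_{\Omega^n}\nabla^n\Phi\;\cD_n\,d\WW^{\otimes n}\,.
\end{equation}
By Lemma \ref{Det}, the right side is the integral of $\Phi$ against a finite signed measure. Both sides equal $1$ for $\Phi=1$. Take $\Phi=1-\1_E$. If all $y_i\geq-m$, then $\nabla^n\Phi=(-1)^n\1_{E^n}$, and \eqref{Law} is \eqref{Series}. Otherwise both sides vanish. The complements of the sets $E$ form a $\pi$-system that generates the Borel sets, so \eqref{Law} holds for all $\Phi$.

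From now on let
$$\Phi(\omega):=F\big(S_{\sqrt\epsilon}\,\omega\big)\,\1\{u>1-m\,,\ \min\omega>-m\}\,.$$
Then $\Phi(\omega\vee(-m))=\Phi(\omega)$, and $\Phi$ vanishes on the constant path $-m$. Since $f(0)=0$, we have $h\geq\cL(0,0;\cdot,1)$, and (L3) gives
\begin{equation}\label{Cut}
\big|\E F(S_{\sqrt\epsilon}\,h)-\E\Phi(h)\big|\leq Ce^{-m^3/C}+C\epsilon^2\,.
\end{equation}

\paragraph{Paths that meet.} Let $n\geq1$, and let $\omega_*$ be the path with the lowest starting point. If no two of the paths meet, they are totally ordered. The terms of $\nabla^n\Phi$ with a given highest path then cancel, unless that path is $\omega_*$. So
\begin{equation}\label{Ordered}
\nabla^n\Phi=(-1)^{n-1}\Phi(\omega_*)\,.
\end{equation}

Suppose instead that $\omega_1$ and $\omega_2$ meet. Then $|u_1-u_2|$ and $|v_1-v_2|$ are at most $r_1+r_2$. The determinant vanishes when $u_1=u_2$, and also when $v_1=v_2$. It is therefore the integral of $\partial_{u_1}\partial_{v_1}\cD_n$ over a rectangle of area at most $(r_1+r_2)^2$. If $r_1+r_2\leq1/2$, Cauchy's estimate on discs of radius $1/2$ gives
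$$|\cD_n|\leq4(r_1+r_2)^2\Lambda_n\,,$$
and otherwise this bound is trivial. Integrating first over $u_2$ and then over $u_1$, we get from \eqref{Weight} that
$$\int_{\Omega^2}\1\{|u_1-u_2|\leq r_1+r_2\}\,(r_1+r_2)^2\,\Theta(\omega_1)\Theta(\omega_2)\,d\WW^{\otimes2}\leq C\,\E\big[(r_1+r_2)^3e^{C(r_1+r_2)}\big]\leq C\epsilon^{3/2}\,.$$
There are fewer than $n^2$ pairs of paths. So the error made by using \eqref{Ordered} for all configurations in \eqref{Law} is at most
\begin{equation}\label{Meet}
Ce^{Cm^{5/2}}\epsilon^{3/2}\sum_{n\geq2}n^2\,2^n\,4^{-n}\leq Ce^{Cm^{5/2}}\epsilon^{3/2}\,.
\end{equation}

\paragraph{The main term.} By symmetry, what remains of \eqref{Law} is
\begin{equation}\label{Rest}
\sum_{n\geq1}\frac{(-1)^{n-1}}{(n-1)!}\int\1\Big\{1-m<u_1<\min_{j\geq2}u_j\Big\}\,F\big(S_{\sqrt\epsilon}\,\omega_1\big)\,\1\{\min\omega_1>-m\}\;\cD_n\,d\WW^{\otimes n}\,.
\end{equation}
The first indicator already forces all paths to lie in $\Omega$. Fix $u_1$ and $\omega_2,\dots,\omega_n$, and let $\mathcal T(v_1)$ be the Taylor polynomial of degree two of $v_1\mapsto\cD_n$ at the point $u_1$. It is a quadratic polynomial in $v_1-u_1$. Because $F$ is balanced, the integral of $F(S_{\sqrt\epsilon}\,\omega_1)\,\mathcal T(v_1)$ over the increments of $\omega_1$ is zero.

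Cauchy's estimate and Lemma \ref{Det} give $|\cD_n-\mathcal T(v_1)|\leq r_1^3\Lambda_n$. Also, $\min\omega_1\leq-m$ forces $r_1\geq1$. Hence
$$\big|\1\{\min\omega_1>-m\}\,\cD_n-\mathcal T(v_1)\big|\leq2r_1^3\Lambda_n\,.$$
By \eqref{Weight}, the absolute value of \eqref{Rest} is at most $Ce^{Cm^{5/2}}\epsilon^{3/2}\sum_nn4^{-n}$. Together with \eqref{Cut} and \eqref{Meet}, this yields
$$\big|\E F(S_{\sqrt\epsilon}\,h)\big|\leq Ce^{Cm^{5/2}}\epsilon^{3/2}+Ce^{-m^3/C}+C\epsilon^2\,.$$
Take $m:=1+(\log(1/\epsilon))^{3/8}$. As $\epsilon\to0$, the power $m^{5/2}$ is negligible compared with $\log(1/\epsilon)$, which in turn is negligible compared with $m^3$. The right side is therefore at most $C\epsilon^{3\alpha/2}$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AlCr}
\textsc{S. Albeverio and A.-B. Cruzeiro}. Global flows with invariant (Gibbs) measures for Euler and Navier-Stokes two dimensional fluids. \emph{Comm. Math. Phys.} {\bf 129} (1990).

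\bibitem{BhBuSo}
\textsc{S. Bhattacharjee, O. Busani and E. Sorensen}. Classification of the eternal solutions and multiple coalescing shocks in the KPZ fixed point. arXiv:2605.26048.

\bibitem{BoCoRe}
\textsc{A. Borodin, I. Corwin and D. Remenik}. Multiplicative functionals on ensembles of non-intersecting paths. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 51} (2015).

\bibitem{BoFePrSa}
\textsc{A. Borodin, P.~L. Ferrari, M. Pr\"ahofer and T. Sasamoto}. Fluctuation properties of the TASEP with periodic initial configuration. \emph{J. Stat. Phys.} {\bf 129} (2007).

\bibitem{BuSeSo}
\textsc{O. Busani, T. Sepp\"al\"ainen and E. Sorensen}. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} {\bf 52} (2024).

\bibitem{CoHa}
\textsc{I. Corwin and A. Hammond}. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} {\bf 195} (2014).

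\bibitem{CoQuRe}
\textsc{I. Corwin, J. Quastel and D. Remenik}. Renormalization fixed point of the KPZ universality class. \emph{J. Stat. Phys.} {\bf 160} (2015).

\bibitem{Da}
\textsc{D. Dauvergne}. Wiener densities for the Airy line ensemble. \emph{Proc. Lond. Math. Soc.} {\bf 129} (2024).

\bibitem{DaOrVi}
\textsc{D. Dauvergne, J. Ortmann and B. Vir\'ag}. The directed landscape. \emph{Acta Math.} {\bf 229} (2022).

\bibitem{DaVi}
\textsc{D. Dauvergne and B. Vir\'ag}. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem{DuSo}
\textsc{A. Dunlap and E. Sorensen}. Invariant measures and shocks in the KPZ fixed point. arXiv:2508.15598.

\bibitem{Fl}
\textsc{F. Flandoli}. Weak vorticity formulation of 2D Euler equations with white noise initial condition. \emph{Comm. Partial Differential Equations} {\bf 43} (2018).

\bibitem{GoJa}
\textsc{P. Gon\c calves and M. Jara}. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} {\bf 212} (2014).

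\bibitem{GuPe}
\textsc{M. Gubinelli and N. Perkowski}. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} {\bf 31} (2018).

\bibitem{HaHe}
\textsc{P. Hall and C.~C. Heyde}. Martingale limit theory and its application. Academic Press, New York (1980).

\bibitem{KPZ}
\textsc{M. Kardar, G. Parisi and Y.-C. Zhang}. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} {\bf 56} (1986).

\bibitem{MaQuRe}
\textsc{K. Matetski, J. Quastel and D. Remenik}. The KPZ fixed point. \emph{Acta Math.} {\bf 227} (2021).

\bibitem{MaWo}
\textsc{M. Maxwell and M. Woodroofe}. Central limit theorems for additive functionals of Markov chains. \emph{Ann. Probab.} {\bf 28} (2000).

\bibitem{MeTw}
\textsc{S. Meyn and R.~L. Tweedie}. Markov chains and stochastic stability. Second edition, Cambridge University Press (2009).

\bibitem{NiQuRe}
\textsc{M. Nica, J. Quastel and D. Remenik}. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} {\bf 8} (2020).

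\bibitem{PeUt}
\textsc{M. Peligrad and S. Utev}. A new maximal inequality and invariance principle for stationary sequences. \emph{Ann. Probab.} {\bf 33} (2005).

\bibitem{Pi}
\textsc{L.~P.~R. Pimentel}. Ergodicity of the KPZ fixed point. arXiv:1708.06006.

\bibitem{QuRe}
\textsc{J. Quastel and D. Remenik}. KP governs random growth off a one dimensional substrate. \emph{Forum Math. Pi} {\bf 10} (2022).

\bibitem{QuSa}
\textsc{J. Quastel and S. Sarkar}. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} {\bf 36} (2023).

\bibitem{SaVi}
\textsc{S. Sarkar and B. Vir\'ag}. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. \emph{Ann. Probab.} {\bf 49} (2021).

\bibitem{Sa}
\textsc{T. Sasamoto}. Spatial correlations of the 1D KPZ surface on a flat substrate. \emph{J. Phys. A} {\bf 38} (2005).

\bibitem{TaSa1}
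\textsc{P. Tassopoulos and S. Sarkar}. Quantitative Brownian regularity of the KPZ fixed point with arbitrary initial data. arXiv:2509.19415.

\bibitem{TaSa2}
\textsc{P. Tassopoulos and S. Sarkar}. The KPZ fixed point and Brownian motion share the same null sets. arXiv:2604.03358.

\bibitem{TrWi}
\textsc{C.~A. Tracy and H. Widom}. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} {\bf 159} (1994).

\bibitem{Vi}
\textsc{B. Vir\'ag}. The heat and the landscape I. arXiv:2008.07241.

\end{thebibliography}
\end{document}
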